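\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Ureg}{U_m^{\mathrm{reg}}}
\title[Curvature kernels of pluricanonical direct images]{Curvature Kernels and Variation of Relative Pluricanonical Direct Images at Every Level}
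\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Fu and Xiao proved that the determinant curvature of the fixed-point metric on $f_*\omega_{X/Y}^{\otimes m}$ has generic rank $\Var(f)$ when the fibers are of general type and their $m$-canonical system is free or birational. We determine the kernel of this curvature at every point of the regularity locus, for every $m\geq2$ with nonzero direct image and for klt pairs of any Kodaira dimension. It is the kernel of the logarithmic Kodaira--Spencer map on the complement of the stable base locus. The generic rank therefore equals the variation whenever the generic fiber has a good minimal model, a condition that recent preprints show to be automatic. As a consequence, the conclusion of the Green--Griffiths bigness conjecture holds at every nonzero level $m\geq2$, with no condition on the pluricanonical map. The numerical dimension and vanishing theorems of Fu and Xiao extend to the same range.
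\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The variation of a family of projective varieties can be measured by the positivity of its pluricanonical direct images. For sufficiently divisible levels this is due to Viehweg, Koll\'ar and Kawamata \cite{Viehweg,Kollar,Kawamata}, with logarithmic versions by Ambro \cite{Ambro} and Kov\'acs--Patakfalvi \cite{KP}. Fu and Xiao \cite{FX} found a local form of this principle. They study a canonical metric on the direct image, which goes back to Berman \cite{Berman}, and identify the null directions of its curvature with the directions of trivial variation.

Their identification uses the $m$-canonical map, which has to be generically finite. At a small level the linear system may consist of a single divisor, and for fibers not of general type the map is never generically finite. We show that the curvature detects the variation in these cases as well.

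\subsection{Curvature kernels and variation}
We work over $\mathbb C$. Let $f:X\to Y$ be a smooth projective morphism of smooth connected varieties, with connected fibers of dimension $n\geq1$. Let $\Delta\geq0$ be a horizontal rational divisor such that $(X,\Delta)$ and all fiber pairs are klt. Fix $m\geq2$ with $m\Delta$ integral, and suppose that
\[
 E_m=f_*\mathcal O_X\bigl(m(K_{X/Y}+\Delta)\bigr)
\]
is locally free of rank $r>0$ and commutes with base change. We call this the \emph{standard setting}.

Choose a log resolution $\pi:\widetilde X\to X$ of $\Delta$ and of the relative base ideal of $E_m$, and write
\[
 K_{\widetilde X}+B=\pi^*(K_X+\Delta)+P,
\]
with $B,P\geq0$ having no common component. The \emph{regularity locus} $\Ureg$ of \cite{FX} is the dense Zariski-open subset of $Y$ over which $\widetilde X$ and all strata of the resolved divisor are smooth. The fixed-point metric $G$ on $E_m$ is smooth there. We write $K$ for its Nakano curvature form and $\tau=\Tr_{E_m}K$ for its determinant curvature.

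For $y\in\Ureg$ put $Z=\widetilde X_y$. Let $Z^\circ\subseteq Z$ be the complement of the stable base locus of $K_Z+B|_Z$. The exact sequence
\begin{equation}\label{eq:tangent}
 0\longrightarrow T_Z(-\log B)\longrightarrow T_{\widetilde X}(-\log B)|_Z
 \longrightarrow T_yY\otimes\mathcal O_Z\longrightarrow0
\end{equation}
gives a Kodaira--Spencer map with values in algebraic cohomology,
\[
 \rho_y^\circ:T_yY\longrightarrow H^1\bigl(Z^\circ,T_Z(-\log B)\bigr).
\]

\begin{introtheorem}[Curvature kernel]\label{thm:kernel}
In the standard setting, at every point $y\in\Ureg$,
\[
 \ker\tau_y=\ker\rho_y^\circ,\qquad
 \ker K_y=(\ker\rho_y^\circ)\otimes E_{m,y}.
\]
In particular, all levels $m\geq2$ with nonzero direct image that are resolved by the same $\pi$ have the same determinant curvature kernel.

If $\Delta=0$, one may replace $Z^\circ$ by the complement in $X_y$ of the stable base locus of $K_{X_y}$. If moreover $K_{X_y}$ is semiample, then $\ker\tau_y$ is the kernel of the ordinary Kodaira--Spencer map.
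\end{introtheorem}

For example, take an effectively parametrized family of manifolds with semiample canonical bundle. Then $G$ is strictly Nakano positive on all of $\Ureg$ for every $m\geq2$ with $E_m\neq0$, even when $r=1$. This range of levels is optimal. At $m=1$, the family of \cite[Theorem~5.11]{FX} has canonically polarized fibers, nonzero Kodaira--Spencer class and a flat metric.

To compare the kernel with birational variation we use the following condition:
\[
 \text{(M)}\quad\text{the geometric generic fiber of $(X,\Delta)$ has a good minimal model.}
\]
For fibers of log general type it holds by \cite{BCHM}. The good minimal model theorem of OpenAI \cite[Theorem~11.1]{OAIab}, reproved by Hu--Ji--Liu \cite[Theorem~1.1]{HJL}, states that every projective log canonical pair with pseudoeffective log canonical divisor has such a model. Thus (M) follows from $r>0$. Since these two papers are recent preprints, we keep (M) visible wherever it is used.

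Let $\Var(f,\Delta)$ be the least transcendence degree of an algebraically closed field $\mathbb C\subseteq k\subseteq\overline{\mathbb C(Y)}$ such that a good minimal model as in (M) is crepant birational to the base change of a projective klt pair over $k$. Birational minimal models are crepant birational, so $\Var(f,0)$ is the usual birational variation $\Var(f)$.

\begin{introtheorem}[Curvature rank and variation]\label{thm:rank}
In the standard setting, assume {\rm(M)}. On a dense Zariski-open subset $U_m^\circ\subseteq\Ureg$,
\[
 \rk\tau=\Var(f,\Delta),\qquad \rk K=r\Var(f,\Delta).
\]
On this subset $\ker\tau$ is an integrable algebraic subbundle of $T_Y$, and $\tau$ descends to a K\"ahler form on its local leaf spaces.
\end{introtheorem}

The closest earlier result is \cite[Theorem~1(2)]{FX}. It gives the rank formula when $\Delta=0$, the general fiber $F$ is of general type, and $|mK_F|$ is free or birational. In \cite[\S\S3--4]{FX2}, Fu and Xiao compare $\ker\tau$ with a classifying map for pairs of log general type, at sufficiently divisible levels where the pluricanonical map is again birational. Theorems~\ref{thm:kernel} and \ref{thm:rank} need neither general type nor any condition on that map.

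The proof of Theorem~\ref{thm:kernel} has three steps. First, a null direction lifts to a holomorphic vector field, defined off a divisor, that preserves the $m$-canonical forms. Second, Hodge theory on a cyclic cover gives a strict bound for the poles of a suitable such lift. This step uses $m\geq2$ and the completeness of the linear system. Third, the strict bound justifies an integration by parts that transfers nullity from level $m$ to every multiple $N$ of $m$. Repeating the first step at level $N$ then leaves poles only in the stable base locus. The argument takes place on one fiber, so the base locus at level $N$ need not vary equisingularly.

The first step adapts Berndtsson's curvature computation \cite{B09}. It uses horizontal lifts as in \cite{Schumacher} and Poincar\'e metrics as in Cao--Guenancia--P\u aun \cite{CGP}. The use of cyclic covers to detect variation is due to Viehweg and Kawamata \cite{Viehweg,Kawamata}. A related argument in Kodaira dimension zero appears in \cite{OAIvar}, where flatness of the top Hodge line of a root cover produces a meromorphic lift whose poles are then contracted. There the poles are controlled by extension theorems, which we do not use.

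\subsection{The Green--Griffiths conjecture without global generation}
Following \cite{FX}, a coherent sheaf of positive rank is \emph{tautologically big} if $\mathcal O(1)$ is big on the reduced component of its quotient projectivization that dominates the base. Green and Griffiths conjectured this property for $\Sym^\ell f_*\omega_{X/Y}^{\otimes m}$ when $\ell\geq h^0(F,mK_F)$. Their hypotheses are maximal variation, general type, and global generation of $mK_F$; see \cite[\S1.2]{FX}. Fu and Xiao proved it for $m\geq2$ and all $\ell\geq1$ when $|mK_F|$ is free or birational.

\begin{introtheorem}[Bigness at every level]\label{thm:big}
Let $f:X\to Y$ be a surjective morphism of smooth connected projective varieties, with connected positive-dimensional fibers and $\Var(f)=\dim Y>0$. Assume that the general fiber is of general type, or more generally that {\rm(M)} holds. If $m\geq2$ and $E_m=f_*\omega_{X/Y}^{\otimes m}$ is nonzero, then the ordinary symmetric power $\Sym^\ell E_m$ is tautologically big for every $\ell\geq1$.
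\end{introtheorem}

Under these hypotheses, bigness in Viehweg's sense is classical \cite{Viehweg,Kawamata}. That notion concerns reflexive symmetric powers, and it does not imply tautological bigness for sheaves that are not locally free \cite[Remark~5.10]{FX}.

\subsection{Numerical dimension and vanishing}
The hypotheses of \cite[Theorem~5]{FX} can be weakened in the same way. Here $\sigma_*>0$ is the uniform pinching constant recalled in Section~\ref{sec:formulas}.

\begin{introtheorem}[Smooth families]\label{thm:vanishing}
Let $f:X\to Y$ be a smooth surjective morphism of smooth connected projective varieties, with connected positive-dimensional fibers and $d=\dim Y>0$. Assume {\rm(M)}, and let $m\geq2$ be such that $E=f_*\omega_{X/Y}^{\otimes m}$ has rank $r>0$.
\begin{enumerate}
\item The line bundles $\det E$ and $\mathcal O_{\mathbb P(E)}(1)$ are nef, of numerical dimensions $\Var(f)$ and $r-1+\Var(f)$.
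\item For integers $a\geq1$ and $0\leq b<a\sigma_*$, and every $Q\in\operatorname{Pic}^0(Y)$,
\[
 H^q\bigl(Y,K_Y\otimes\Sym^aE\otimes(\det E)^{-b}\otimes Q\bigr)=0
 \qquad(q>d-\Var(f)).
\]
\end{enumerate}
\end{introtheorem}

Section~\ref{sec:formulas} expresses curvature nullity by integrals on one fiber. Section~\ref{sec:lifts} constructs holomorphic lifts, and Section~\ref{sec:poles} bounds their poles and changes the level. Theorems~\ref{thm:kernel} and \ref{thm:rank} are proved in Section~\ref{sec:variation}, and the global applications in Section~\ref{sec:global}.

\section{Fixed-point metrics and variation formulas}\label{sec:formulas}

\subsection{The metric and its curvature}
We regard sections of $E_m$ as rational relative $m$-canonical forms. They are also the sections of $m(K_{\widetilde X/Y}+B)$. For a frame $\sigma_i=f_i\,dz^{\otimes m}$, put $F=(f_1,\dots,f_r)$ and $\alpha=(m-1)/m$. The matrix $G_y$ is the unique positive definite fixed point of
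\[
 T_y(A)=\int_{X_y}F^*F\,(FA^{-1}F^*)^{-\alpha}\,dV.
\]
It depends only on the space of rational forms $E_{m,y}$, and not on the birational model used to integrate. We use two results of Fu and Xiao.
\begin{enumerate}
\item[(F1)] The map $(y,A)\mapsto T_y(A)$ and the metric $G$ are smooth over $\Ureg$. If $G_y=I$ and $L=D_AT_y|_I$, then $I-L$ is invertible and $\Tr L(S)=\alpha\Tr S$ \cite[Theorem~2.6 and Lemma~3.3]{FX}.
\item[(F2)] On $\Ureg$ one has $\tau\geq0$ and $\sigma\,\tau\otimes I\leq K\leq r\,\tau\otimes I$ in the Nakano sense, with a locally uniform constant $\sigma>0$. Hence $\ker K=(\ker\tau)\otimes E_m$. If $\Delta=0$ and $Y$ is compact, one constant $\sigma_*$ works on all of $\Ureg$ \cite[Theorems~3.4 and 3.7]{FX}.
\end{enumerate}

Until the end of Section~\ref{sec:poles}, fix $y\in\Ureg$ and $0\neq\xi\in T_yY$. Let $\mathcal X\to\mathbb D$ be the restriction of $\widetilde X$ to a small disk with coordinate $t$, where $\partial_t=\xi$ at $t=0$. Its central fiber is $Z$. A relative divisor and its restriction to $Z$ are denoted by the same letter. For a multiple $N$ of $m$ put
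\[
 R_N=H^0\bigl(Z,N(K_Z+B)\bigr).
\]
The base ideal of $R_m$ is principal. Let $D$ be the reduced divisor formed by its zero locus and the support of $B$. Let $D^+\geq D$ be a reduced relative SNC divisor on $\mathcal X$, and put $U=Z\setminus D^+$. The elements of $R_N$ have no common zero on $U$. For a prime divisor $\Gamma\subset Z$, we write $b_\Gamma\in[0,1)$ for its coefficient in $B$.

\subsection{Lifts and densities}
A \emph{lift} is a smooth section $v=\partial_t+a^j\partial_j$ of $T_{\mathcal X}|_U$, written in relative coordinates $(t,z)$. Repeated indices are summed. A \emph{first-order $N$-form} is a holomorphic section $\sigma=f\,dz^{\otimes N}$ of $\omega_{\mathcal X/\mathbb D}^{\otimes N}$ modulo $t^2$, over $U$. Its Lie derivative
\[
 \Lie_v\sigma=\bigl(v(f)+Nf\,\partial_ja^j\bigr)dz^{\otimes N}
\]
is an $N$-canonical form on $U$, and $\Lie_v(\sigma+t\sigma')=\Lie_v\sigma+\sigma'$. The real function
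\[
 q(v)=\partial_{\bar k}a^j\,\overline{\partial_{\bar j}a^k}
\]
is the trace of the composite of $\dbar v$ with its conjugate, so it does not depend on coordinates.

For a relative density with local coefficient $M(t,z)$, define along $t=0$
\begin{align}
 \mathfrak d_v(M)&=M_t+\partial_j(a^jM),\label{eq:d}\\
 \mathfrak j_v(M)&=M_{t\bar t}
 +\partial_j\bigl(a^jM_{\bar t}+a^j\partial_{\bar k}(M\bar a^k)\bigr)
 +\partial_{\bar k}\bigl(\bar a^kM_t-Ma^j\partial_j\bar a^k\bigr).\label{eq:j}
\end{align}
When \eqref{eq:j} is expanded, the second derivatives of $\bar a^k$ cancel, leaving
\[
 \mathfrak j_v(M)=\ddbar M(v,\bar v)+(\partial_ja^j)\,\bar v(M)
 +\overline{\partial_ja^j}\,v(M)+\bigl(|\partial_ja^j|^2-q(v)\bigr)M.
\]
Here $\ddbar M(v,\bar v)$ is the complex Hessian in all the variables $(t,z)$. For $M=e^\varphi$, put $\dv_Mv=v(\varphi)+\partial_ja^j$. Then
\begin{equation}\label{eq:intrinsic}
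 \mathfrak d_v(M)=(\dv_Mv)M,\qquad
 \mathfrak j_v(M)=\bigl(|\dv_Mv|^2+\ddbar\varphi(v,\bar v)-q(v)\bigr)M.
\end{equation}
These expressions are independent of coordinates. By linearity in $M$, both $\mathfrak d_v(M)$ and $\mathfrak j_v(M)$ are well-defined densities on $U$ for every $M$. They involve only $M,M_t,M_{\bar t},M_{t\bar t}$ along $t=0$. They therefore make sense when $M$ is a smooth function of first-order forms and their conjugates.

In a chart where $D^+=\{w_1\cdots w_k=0\}$, the \emph{logarithmic coordinates} are $x_j=\log w_j$ for $j\leq k$ and $x_j=w_j$ for $j>k$. Call a smooth function on $U$ \emph{tame} if, near every point of $Z$, it and each of its derivatives in $x,\bar x$ are bounded by a constant times a power of $1+\sum_{j\leq k}|\re x_j|$. A lift is tame if its coefficients in the coordinates $(t,x)$ are tame.

Let $\kappa_0$ be a K\"ahler form on $\mathcal X$ in the class of a relatively ample line bundle. For the components $\Gamma$ of $D^+$, choose defining sections $s_\Gamma$ of small norm. For $C\gg0$ the form
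\[
 \kappa=C\kappa_0-\sum_\Gamma i\ddbar\log(-\log|s_\Gamma|^2)
\]
restricts to a complete K\"ahler metric on $U$, locally comparable to
\begin{equation}\label{eq:poincare}
 \sum_{j\leq k}\frac{|dx_j|^2}{(\re x_j)^2}+\sum_{j>k}|dx_j|^2.
\end{equation}
Let $v_0$ be its horizontal lift, defined by $\kappa_{t\bar l}+a^j\kappa_{j\bar l}=0$. In logarithmic coordinates the coefficients of $\kappa$ are tame, and by \eqref{eq:poincare} so is the inverse of its vertical block. Thus $v_0$ is tame. Differentiating the defining equation and using $d\kappa=0$ shows that $\kappa_{j\bar l}\,\partial_{\bar k}a^j$ is symmetric in $k,l$.

\subsection{Null systems}
Let $F=(\sigma_1,\dots,\sigma_p)$ be first-order $N$-forms whose values at $t=0$ are a basis of $R_N$. Associate with $F$ the relative densities
\[
 M_{ij}=\sigma_i\bar\sigma_j|F|^{2/N-2},\qquad
 \mu=\sum_iM_{ii}=|F|^{2/N}=e^\varphi.
\]
Since $b_\Gamma<1$, every tame function is $\mu$-integrable.

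\begin{definition}\label{def:null}
The system $F$ is \emph{null} if $|\dv_\mu v_0|^2+\ddbar\varphi(v_0,\bar v_0)$ is $\mu$-integrable and
\begin{equation}\label{eq:null}
 \int_U\mathfrak d_{v_0}(M_{ij})=0\quad\text{for all }i,j,
 \qquad\int_U\mathfrak j_{v_0}(\mu)=0.
\end{equation}
\end{definition}

The integrability condition makes these integrals absolutely convergent, by \eqref{eq:intrinsic} and \eqref{eq:sum-e} below.

\begin{lemma}\label{lem:criterion}
For any choice of $D^+$, one has $\xi\in\ker\tau_y$ if and only if $E_m|_{\mathbb D}$ has a holomorphic frame near $0$ that is $G$-orthonormal at $0$ and is null.
\end{lemma}
\begin{proof}
Let $F$ be a holomorphic frame with $G(0)=I$. In logarithmic coordinates, $M_{ij}$ is a smooth function of $(t,w)$ times a fixed monomial $\prod_{l\leq k}|w_l|^{2\gamma_l}$ with all $\gamma_l>0$. For $\mu$ the smooth factor is positive. Hence the function in Definition~\ref{def:null} is tame, and so integrable.

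Decompose $M_{ij}$ by a smooth partition of unity on $\mathcal X$. In each chart, the terms in parentheses in \eqref{eq:d} and \eqref{eq:j} decay exponentially, with their derivatives, as $\re x_l\to-\infty$. Their divergences integrate to zero. Therefore
\[
 \partial_t\int M_{ij}=\int_U\mathfrak d_{v_0}(M_{ij}),\qquad
 \partial_t\partial_{\bar t}\int\mu=\int_U\mathfrak j_{v_0}(\mu)
\]
at $t=0$. Thus $F$ is null exactly when $S(t)=T_t(I)$ satisfies $S_t=0$ and $\Tr S_{t\bar t}=0$ at the origin.

Differentiating $G=T_t(G)$ gives $(I-L)G_t=S_t$. So $S_t=0$ if and only if the frame is Chern normal. In that case a second differentiation gives $(I-L)G_{t\bar t}=S_{t\bar t}$, and (F1) yields $\Tr S_{t\bar t}=-\tau(\xi,\xi)/m$. Chern-normal frames exist and $\tau\geq0$, so the lemma follows.
\end{proof}

\section{Holomorphic lifts of null systems}\label{sec:lifts}

Let $F$ be a system of level $N$ as above, and put $\psi=(N-1)\varphi$. Let $\mathcal H$ be the Hilbert space of measurable $N$-canonical forms $\gamma$ on $U$ with
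\[
 \|\gamma\|^2=\int_U|\gamma|^2e^{-\psi}=\int_U|\gamma|^2|F|^{2/N-2}<\infty.
\]
Norms of tensors with values in $NK_U$ are taken with this weight and the metric $\kappa$. We do not assume that the base ideal of $R_N$ is principal.

\begin{lemma}\label{lem:gap}
The holomorphic elements of $\mathcal H$ are those of $R_N$. There is a constant $C$ such that $\|\gamma\|\leq C\|\dbar\gamma\|$ for all $\gamma\in\mathcal H$ orthogonal to $R_N$.
\end{lemma}
\begin{proof}
In a local frame of $N(K_Z+B)$ the squared norm is $\int|g|^2e^{-\psi'}dV_w$, where
\[
 \psi'=\Bigl(1-\frac1N\Bigr)\log|F|^2+\sum b_\Gamma\log|w_\Gamma|^2
\]
and $F$ now denotes the row of holomorphic coefficients. This weight is plurisubharmonic and bounded above. A holomorphic $g$ of finite norm is thus square integrable and extends across $D^+$. The reverse inclusion follows from $b_\Gamma<1$.

If the inequality fails, there are unit vectors $\gamma_h\perp R_N$ with $\|\dbar\gamma_h\|\to0$. Any weak limit is holomorphic and orthogonal to $R_N$, so $\gamma_h\to0$ weakly. On a small polydisc $\Omega$ put
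\[
 \varrho=|w|^2-\sum_{j\leq k}\log(-\log|w_j|^2).
\]
Then $i\ddbar\varrho$ is comparable to $\kappa$, and $i\partial\varrho\wedge\dbar\varrho\leq C\,i\ddbar\varrho$. For such a function on a pseudoconvex domain, the Donnelly--Fefferman theorem \cite{DF,B96} solves $\dbar g=a$, for $\dbar$-closed $a$ and any plurisubharmonic $\psi'$, with
\[
 \int|g|^2e^{-\psi'}dV\leq C'\int|a|^2_{i\ddbar\varrho}\,e^{-\psi'}dV.
\]
Applying it on $\Omega\setminus D^+$, we write $\gamma_h=g_h+g'_h$ with $\|g'_h\|\to0$ and $g_h$ holomorphic on $\Omega$. The $g_h$ tend to zero weakly, hence locally uniformly.

On a log resolution of $\psi'$, the measure $e^{-\psi'}dV$ is locally $\prod|z_j|^{2c_j}$ times a smooth positive density. The pullbacks of the $g_h$ are divisible by $\prod z_j^{n_j}$, where $n_j$ is the least nonnegative integer with $n_j+c_j>-1$. The quotients tend to zero locally uniformly by the maximum principle. So the weighted norm of $g_h$ on a smaller polydisc tends to zero. Covering $Z$ by finitely many smaller polydiscs gives $\|\gamma_h\|\to0$, a contradiction.
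\end{proof}

\begin{proposition}[Existence of a lift]\label{prop:lift}
If $F$ is null, there is a holomorphic lift $v$ on $U$ such that
\[
 \Lie_v\sigma_i=0\quad\text{for all }i,\qquad
 \int_U|v-v_0|_\kappa^2\,d\mu<\infty.
\]
\end{proposition}
\begin{proof}
\emph{An integral identity.} Fix $i$ and write $\sigma_i=f\,dz^{\otimes N}$. Consider smooth sections $V=f\partial_t+\eta^j\partial_j$ of $T_{\mathcal X}|_U\otimes NK_U$. Put
\[
 \delta V=f_t-f\psi_t+\partial_j\eta^j-\psi_j\eta^j,\qquad
 q(V)=\partial_{\bar k}\eta^j\,\overline{\partial_{\bar j}\eta^k}.
\]
Where $f\neq0$, the quotient $V/\sigma_i$ is a lift and $\delta V=\sigma_i\dv_{M_{ii}}(V/\sigma_i)$. By \eqref{eq:intrinsic},
\begin{equation}\label{eq:twisted}
 \mathfrak j_{V/\sigma_i}(M_{ii})
 =\bigl(|\delta V|^2-\ddbar\psi(V,\bar V)-q(V)\bigr)e^{-\psi}.
\end{equation}
For this lift and $M=|f|^2e^{-\psi}$, the two expressions in parentheses in \eqref{eq:j} are
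\[
 \eta^j\partial_{\bar t}(\bar fe^{-\psi})+\eta^j\partial_{\bar k}(\bar\eta^ke^{-\psi}),
 \qquad
 \bar\eta^k\partial_t(fe^{-\psi})-\eta^j(\partial_j\bar\eta^k)e^{-\psi}.
\]
They are smooth across $\{f=0\}$. Changing $\eta$ on a compact subset of a chart therefore does not change the integral of \eqref{eq:twisted}. The same holds for any compactly supported change, which is a finite sum of such changes.

Put $e_i=\delta(\sigma_iv_0)$. Summing \eqref{eq:twisted} over $i$ and comparing with \eqref{eq:intrinsic} for $\mu$ gives the first of the identities
\begin{equation}\label{eq:sum-e}
 \sum_i|e_i|^2e^{-\psi}=\bigl(|\dv_\mu v_0|^2+N\ddbar\varphi(v_0,\bar v_0)\bigr)\mu,
 \qquad
 \mathfrak d_{v_0}(M_{ij})=e_i\bar\sigma_je^{-\psi}.
\end{equation}
The second follows from \eqref{eq:d}. Nullity now shows that $e_i\in\mathcal H$ and $e_i\perp R_N$.

For $\gamma_i\in C_c^\infty(U,NK_U)$ take
\begin{equation}\label{eq:Vi}
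 V_i=\sigma_iv_0+\operatorname{grad}\gamma_i,\qquad
 \operatorname{grad}\gamma=\kappa^{\bar kj}(\partial_{\bar k}\gamma)\,\partial_j.
\end{equation}
Then $\delta V_i=e_i-\Box\gamma_i$, where $\Box=\dbar^*\dbar$ on $\mathcal H$. With its vector index lowered, $\dbar V_i$ is symmetric. Indeed, this holds for $v_0$, and the gradient contributes $\nabla_{\bar k}\nabla_{\bar l}\gamma_i$. Hence $q(V_i)=|\dbar V_i|_\kappa^2$. The invariance of the integral of \eqref{eq:twisted} and the last condition in \eqref{eq:null} give
\begin{equation}\label{eq:energy}
 \sum_i\Bigl(\|\dbar V_i\|^2+\int_U\ddbar\psi(V_i,\bar V_i)e^{-\psi}\Bigr)
 =\sum_i\|e_i-\Box\gamma_i\|^2.
\end{equation}
All terms on the left are nonnegative.

\emph{Passage to the limit.} Since $\kappa$ is complete, $\Box$ is essentially self-adjoint on compactly supported smooth sections \cite{Chernoff}. By Lemma~\ref{lem:gap}, its closure is invertible on $R_N^\perp$. Solve $\Box\gamma_i=e_i$. The solution is smooth by ellipticity, and $\|\dbar\gamma_i\|<\infty$. Define $V_i$ by \eqref{eq:Vi}. Approximate $\gamma_i$ by compactly supported sections in the graph norm of $\Box$. Their gradients converge in $L^2$, so \eqref{eq:energy} gives
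\[
 \dbar V_i=0,\qquad\ddbar\psi(V_i,\bar V_i)=0,\qquad\delta V_i=0.
\]
Thus $v_i=V_i/\sigma_i$ is a holomorphic lift on $U\cap\{\sigma_i\neq0\}$. The form $i\ddbar\psi$ is a positive multiple of the pullback of the Fubini--Study form by $\Phi=[\sigma_1:\dots:\sigma_p]$. Hence $v_i$ annihilates all the ratios $\sigma_j/\sigma_i$. The quotient $M_{ii}/|\sigma_i|^{2/N}$ is a function of these ratios, so $\delta V_i=0$ gives $\Lie_{v_i}\sigma_i=0$. It follows that $\Lie_{v_i}\sigma_j=0$ for every $j$.

\emph{Gluing.} Where both lifts are defined,
\[
 u=v_i-v_j=\operatorname{grad}h,\qquad h=\gamma_i/\sigma_i-\gamma_j/\sigma_j.
\]
This field satisfies $\dv_\mu u=0$ and $d\Phi(u)=0$. Let $\chi\geq0$ be the pullback by $\Phi$ of a smooth function with compact support in the locus where the $i$th and $j$th coordinates are nonzero. Then $u(\chi)=0$. On the support of $\chi$, both $|\sigma_i|$ and $|\sigma_j|$ are comparable to $|F|$, so $h$ and $|u|_\kappa$ lie in $L^2(\chi\mu)$. Completeness provides compactly supported cutoffs $\zeta_R\to1$ with $\sup|d\zeta_R|_\kappa\to0$. Integration by parts gives
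\[
 \int\zeta_R\chi|u|_\kappa^2\,d\mu=\int\zeta_R\chi\,u(\bar h)\,d\mu
 =-\int\chi\,\bar h\,u(\zeta_R)\,d\mu\longrightarrow0.
\]
Hence $u=0$, and the $v_i$ glue to a holomorphic lift $v$ on $U$. Finally,
\[
 \int_U|v-v_0|_\kappa^2\,d\mu=\sum_i\|\dbar\gamma_i\|^2<\infty.\qedhere
\]
\end{proof}

\section{Poles of lifts and change of level}\label{sec:poles}

Let $s$ be a holomorphic section of $E_m|_{\mathbb D}$ such that $s(0)\in R_m$ is general. Let $H$ be the moving part of its divisor, which is zero if $r=1$. By Bertini's theorem, $D+H$ is a reduced relative SNC divisor near $t=0$. In this section we take
\[
 D^+=D+H,\qquad \nu=|s|^{2/m}.
\]
For a component $\Gamma$ of $D^+$, let $a_\Gamma$ be the order of $s$ along $\Gamma$ as a section of $m(K_Z+B)$. Put $\beta_\Gamma=1-b_\Gamma+a_\Gamma/m$. In logarithmic coordinates, $\nu$ is $\prod|w_\Gamma|^{2\beta_\Gamma}$ times a smooth positive function. Every component has $a_\Gamma>0$ or $b_\Gamma>0$. Since $m\geq2$, this gives
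\begin{equation}\label{eq:beta}
 0<\beta_\Gamma<a_\Gamma+1.
\end{equation}

\subsection{The cyclic cover}

\begin{proposition}[Strict pole bound]\label{prop:poles}
Suppose that some holomorphic lift $v$ on $U$ satisfies $\Lie_vs=0$. Then there is such a lift whose coefficients in logarithmic coordinates are meromorphic, with pole order strictly less than $\beta_\Gamma$ along each component $\Gamma$ of $D^+$.
\end{proposition}
\begin{proof}
Let $U'\to U$ be the cyclic \'etale cover, possibly disconnected, that parametrizes the $m$th roots of $s$ in $K_U$. It carries a tautological $n$-form $\omega$ with $\omega^m=s$. Normalize $Z$ in $U'$ and resolve equivariantly by blowups over $D^+$. This gives $\varpi:W\to Z$ with $W$ smooth projective and $D_W=W\setminus U'$ an SNC divisor. We call a form on $W$ an \emph{eigenform} if it transforms under the covering group as $\omega$ does. Pullback by $\varpi$ is omitted from the notation.

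\emph{A closed form on $W$.} Choose a smooth section $v_1=\partial_t+a_1^j\partial_{x_j}$ of $T_{\mathcal X}(-\log D^+)$ over all of $Z$. The function $\dv_\nu v_1$ is smooth on $Z$. Since $v$ is holomorphic and $\dv_\nu v=0$, on $U'$ we have
\begin{equation}\label{eq:Lambda}
 \Lambda:=d(\iota_{v_1-v}\,\omega)
 =(\dv_\nu v_1)\,\omega+\dbar a_1^j\wedge\iota_{\partial_{x_j}}\omega.
\end{equation}
Over a chart of $Z$, write $\omega=h\,dx_1\wedge\dots\wedge dx_n$. The $dx_j$ are logarithmic forms on $W$. The function $h$ is holomorphic and vanishes on $D_W$, because all $\beta_\Gamma$ are positive. So $\omega$ and the forms $\iota_{\partial_{x_j}}\omega$ are sections of $\Omega_W^\bullet(\log D_W)(-D_W)$.

It follows that $\Lambda$ extends to a smooth closed eigenform on $W$, with components of types $(n,0)$ and $(n-1,1)$. Its pullback to each component of $D_W$ is zero. The complex $\Omega_W^\bullet(\log D_W)(-D_W)$ computes the compactly supported cohomology of $U'$. Hence $[\Lambda]$, and also the class of every holomorphic $n$-form, lies in the image of $H^n_c(U')\to H^n(W)$.

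\emph{Vanishing of its class.} By \eqref{eq:Lambda}, $\Lambda$ is exact on $U'$. So its cup product with the image of $H^n_c(U')$ vanishes. This image is stable under conjugation. Pairing with conjugates of holomorphic forms shows that $[\Lambda]$ has type $(n-1,1)$, and we also obtain $\int_W\Lambda\wedge\bar\Lambda=0$.

The class $[\Lambda]$ is primitive for a suitable K\"ahler class. Indeed, $W$ has a K\"ahler class $[\kappa_0]-\sum\epsilon_j[W_j]$, where the $W_j$ are the components of $D_W$. We know that $[\Lambda]\cdot[W_j]=0$. Since $v$ is holomorphic and $\kappa_0$ is closed on $\mathcal X$, the $(0,1)$-form $\iota_v\kappa_0$ on $U$ is $\dbar$-closed. Therefore
\[
 \Lambda\wedge\kappa_0=\pm d(\omega\wedge\iota_{v_1-v}\kappa_0)
 =\pm d(\omega\wedge\iota_{v_1}\kappa_0),
\]
and the last primitive is smooth on $W$. This proves primitivity.

The Hodge--Riemann relations now give $[\Lambda]=0$. The differential on smooth forms is strict for the Hodge filtration, so $\Lambda=d\eta$ for a smooth $(n-1,0)$-form $\eta$ on $W$. By averaging we take $\eta$ to be an eigenform.

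\emph{Vanishing of the boundary values.} The pullbacks $\eta_j=\eta|_{W_j}$ are closed, so they are holomorphic forms of top degree. Equip $\bigoplus_jH^0(W_j,K_{W_j})$ with its $L^2$ inner product, which is invariant under the covering group. After subtracting a holomorphic eigenform from $\eta$, we may assume that $(\eta_j)$ is orthogonal to the restrictions of all holomorphic $(n-1)$-forms on $W$. We claim that then every $\eta_j$ vanishes.

Consider the residue sequence
\[
 0\longrightarrow K_W\longrightarrow\sum_jK_W(W_j)\longrightarrow\bigoplus_jK_{W_j}\longrightarrow0.
\]
Its connecting map to $H^1(W,K_W)$ is Serre dual to the restriction map
\[
 H^{n-1}(W,\mathcal O_W)\longrightarrow\bigoplus_jH^{n-1}(W_j,\mathcal O_{W_j}).
\]
Every class in $H^{n-1}(W,\mathcal O_W)$ is represented by the conjugate of a holomorphic form. So $(\eta_j)$ has zero image in $H^1(W,K_W)$. It is thus the residue of an eigenform $\Xi\in H^0(W,K_W(D_W))$.

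Write $\Xi=g\omega$. The function $g$ is invariant, so it is a rational function on $Z$, regular on $U$. Over a general point of $\Gamma=\{w_1=0\}$, the map $\varpi$ is given by $w_1=z_1^e$, and $h$ has order $e\beta_\Gamma$ in $z_1$. Since $\Xi$ has at most a logarithmic pole, $\ord_\Gamma g\geq-\beta_\Gamma$. By \eqref{eq:beta} and integrality, $\ord_\Gamma g\geq-a_\Gamma$. Hence $gs$ belongs to the complete space $R_m$.

Since $s(0)$ is general, every element of $R_m$ vanishes to order at least $a_\Gamma$ along each component of $D$. Consequently $g$ has no pole along $D$ and at most a simple pole along $H$. Along $H$ we have $\beta_\Gamma=1+1/m>1$, so $\int|g|^2d\nu<\infty$. Thus $\Xi$ is square integrable and hence holomorphic. Its residues vanish, which proves the claim.

\emph{The new lift.} Define a vector field $u$ on $U'$ by $\iota_u\omega=\eta$. It is invariant and descends to $U$. Put $v'=v_1-u$. Then $d(\iota_{v'-v}\omega)=\Lambda-d\eta=0$. So $v'$ is holomorphic and $\Lie_{v'}s=0$.

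Over a general point of $\Gamma=\{w_1=0\}$ we have $dx_1=e\,dz_1/z_1$. Write $u=u^j\partial_{x_j}$. Smoothness of $\eta$ gives $hu^j=O(|z_1|)$ for $j\geq2$, and the claim gives the same bound for $j=1$. The coefficients of $v'$ are therefore $o(|w_1|^{-\beta_\Gamma})$. They are holomorphic on $U$, so the Riemann and Hartogs extension theorems finish the proof.
\end{proof}

\subsection{Transfer to higher levels}
The lift just obtained need not be square integrable for the density $\mu$ of a higher level. We reach $\mu$ from $\nu$ by approximating the exponential function with polynomials.

\begin{proposition}[Change of level]\label{prop:level}
Let $v$ be a lift as in the conclusion of Proposition~\ref{prop:poles}, and let $N$ be a multiple of $m$. Every basis of $R_N$ extends uniquely to first-order forms $F=(\sigma_i)$ on $U$ with $\Lie_v\sigma_i=0$, and this system is null. If $N=m$, then $F$ is induced by a holomorphic frame of $E_m|_{\mathbb D}$ near $0$.
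\end{proposition}
\begin{proof}
The rule $\Lie_v(\sigma+t\sigma')=\Lie_v\sigma+\sigma'$ gives unique local extensions, which therefore glue. On $U$ we may use local coordinates in which $v=\partial_t$. In these coordinates $s$ and the $\sigma_i$ are independent of $t$ modulo $t^2$. Put
\[
 u=v_0-v,\qquad c=\dv_\nu u=\dv_\nu v_0,\qquad q=q(v_0),
\]
\[
 g_i=\sigma_i/s^{N/m},\qquad \Psi=\frac1N\log\sum_i|g_i|^2.
\]
The functions $c$ and $q$ are tame, and $\mu=e^\Psi\nu$. The function $\Psi$ is smooth and plurisubharmonic on $U$, and grows at most linearly in the $|\re x_j|$. It is bounded below, since $1$ lies in the span of the $g_i$. After rescaling $s$ we may assume that $\Psi\geq0$.

For a smooth real function $P$ on $U$, regarded as independent of $t$, we have $\mathfrak j_{v_0}(P\nu)=\mathcal J(P)\nu$, where
\[
 \mathcal J(P)=\ddbar P(u,\bar u)+2\re\bigl(\bar c\,u(P)\bigr)+(|c|^2-q)P.
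\]
By \eqref{eq:j} and a partition of unity, $\int\mathcal J(P)\,d\nu=0$ when $P$ has compact support.

\emph{Boundary terms.} Let $\zeta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $R\geq1$ put
\[
 \zeta_R=\prod_\Gamma\zeta\bigl(-R^{-1}\log|s_\Gamma|^2\bigr).
\]
In logarithmic coordinates the derivatives of $\zeta_R$ are uniformly bounded, and they vanish on any fixed compact set for large $R$. The coefficients of $u$ and their first derivatives are bounded by $\prod|w_\Gamma|^{1-\lceil\beta_\Gamma\rceil}$ times a polynomial in the $|\re x_j|$. Since $\beta_\Gamma+1-\lceil\beta_\Gamma\rceil>0$, a product of at most two of them remains $\nu$-integrable after multiplication by any such polynomial. This is where the strict pole bound is used.

Let $P$ have polynomial growth in the $|\re x_j|$. Expand $\mathcal J(\zeta_RP)$ and integrate the term $2\re(u(\zeta_R)\bar u(P))$ by parts. The terms containing $c$ cancel, and we get
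\[
 \int\zeta_R\,\mathcal J(P)\,d\nu
 =\int P\,\Bigl(2\re\bar u\bigl(u(\zeta_R)\bigr)-\ddbar\zeta_R(u,\bar u)\Bigr)d\nu.
\]
No derivative of $P$ occurs on the right. Dominated convergence gives
\begin{equation}\label{eq:no-boundary}
 \lim_{R\to\infty}\int\zeta_R\,\mathcal J(P)\,d\nu=0.
\end{equation}

\emph{The second-order condition.} For an integer $k\geq2$ put $\chi_k(x)=(1+x/k)^k$. On $x\geq0$, the functions $\chi_k,\chi_k',\chi_k''$ are positive, bounded by $e^x$, and converge to $e^x$. They also satisfy $(\chi_k')^2\leq2\chi_k\chi_k''$. Evaluating them at $\Psi$, we obtain
\begin{align*}
 \mathcal J(\chi_k(\Psi))
 &=\chi_k''|u\Psi|^2+\chi_k'\,\ddbar\Psi(u,\bar u)
   +2\chi_k'\re(\bar c\,u\Psi)+(|c|^2-q)\chi_k\\
 &\geq\tfrac12\chi_k''|u\Psi|^2+\chi_k'\,\ddbar\Psi(u,\bar u)-(3|c|^2+|q|)e^\Psi.
\end{align*}
Apply \eqref{eq:no-boundary} to $P=\chi_k(\Psi)$. Fatou's lemma, first as $R\to\infty$ and then as $k\to\infty$, gives
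\begin{equation}\label{eq:caccioppoli}
 \int_U\Bigl(\tfrac12|u\Psi|^2+\ddbar\Psi(u,\bar u)\Bigr)d\mu
 \leq\int_U(3|c|^2+|q|)\,d\mu<\infty.
\end{equation}
Since $\dv_\mu v_0=c+u\Psi$ and $\ddbar\varphi(v_0,\bar v_0)=\ddbar\Psi(u,\bar u)$, this is the integrability required in Definition~\ref{def:null}. It also shows that all the functions $\mathcal J(\chi_k(\Psi))$ are dominated by one $\nu$-integrable function. Taking the same two limits by dominated convergence, we find
\[
 \int_U\mathfrak j_{v_0}(\mu)=\int_U\mathcal J(e^\Psi)\,d\nu=0.
\]

\emph{The first-order conditions.} Write $M_{ij}=p_{ij}e^\Psi\nu$ with $p_{ij}=g_i\bar g_j/\sum_l|g_l|^2$. This function is pulled back from projective space. It is therefore bounded, and $|up_{ij}|^2\leq C\,\ddbar\Psi(u,\bar u)$.

For $k\geq1$ the function $P_k=p_{ij}e^\Psi\zeta(\Psi/k)$ is bounded. By \eqref{eq:caccioppoli}, the functions $u(P_k)+cP_k$ are dominated by one $\nu$-integrable function. The divergence theorem for $\zeta_RP_ku$ gives
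\[
 \int\zeta_R\bigl(u(P_k)+cP_k\bigr)d\nu=-\int P_k\,u(\zeta_R)\,d\nu,
\]
and the right side tends to zero as $R\to\infty$. Letting $k\to\infty$ afterwards gives $\int_U\mathfrak d_{v_0}(M_{ij})=0$. Thus $F$ is null.

\emph{The case $N=m$.} Let $\tilde\sigma_i$ be a holomorphic section of $E_m|_{\mathbb D}$ that agrees with $\sigma_i$ at $t=0$. On $U$,
\[
 \Lie_v\tilde\sigma_i=\Lie_{v_0}\tilde\sigma_i-mc\,\sigma_i-u(g_i)\,s.
\]
The first two terms are bounded by $|F|$ times a polynomial in the $|\re x_j|$, so they lie in $\mathcal H$. The third lies in $\mathcal H$ by \eqref{eq:caccioppoli} and the identity
\[
 \sum_i|u(g_i)|^2=\bigl(m\,\ddbar\Psi(u,\bar u)+m^2|u\Psi|^2\bigr)\sum_i|g_i|^2.
\]
The left side $\Lie_v\tilde\sigma_i$ is holomorphic, so it belongs to $R_m$ by Lemma~\ref{lem:gap}. Extend it to a section $\sigma_i'$ of $E_m|_{\mathbb D}$. Then $\Lie_v(\tilde\sigma_i-t\sigma_i')=0$, and by uniqueness the frame $(\tilde\sigma_i-t\sigma_i')$ induces $F$.
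\end{proof}

\section{Curvature kernels and birational variation}\label{sec:variation}

\subsection{The Kodaira--Spencer kernel}
The log canonical ring of a projective klt pair is finitely generated \cite[Corollary~1.1.2]{BCHM}. Fix a multiple $N$ of $m$ such that $\bigoplus_kR_{kN}$ is generated by $R_N$. The base locus of $R_N$ is then $Z\setminus Z^\circ$, and it is contained in $D$. If $\Sigma$ is the fixed divisor of $R_N$, the fixed divisor of $R_{kN}$ is $k\Sigma$.

By \eqref{eq:tangent}, a vector $\xi$ lies in $\ker\rho_y^\circ$ exactly when it lifts to a regular algebraic section of $T_{\mathcal X}(-\log B)|_Z$ over $Z^\circ$.

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
Let $0\neq\xi\in\ker\tau_y$. Lemma~\ref{lem:criterion} and Proposition~\ref{prop:lift}, with $D^+=D$, give a frame of $E_m|_{\mathbb D}$ and a holomorphic lift on $Z\setminus D$ that preserves it. Let $s$ be a general constant linear combination of this frame, and pass to $D^+=D+H$. Propositions~\ref{prop:poles} and \ref{prop:level} give a null system of level $N$. Applying Proposition~\ref{prop:lift} to it, we obtain a holomorphic lift $v=\partial_t+a^j\partial_{x_j}$ on $U$ with
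\[
 \int_U|v-v_0|_\kappa^2\,d\mu<\infty,
\]
where $\mu$ is the density of level $N$. Since $\mu$ dominates a positive multiple of $\nu$, the $a^j$ are meromorphic. So $v$ is rational.

Let $\Gamma=\{w_1=0\}$ be a component of $D^+$ that meets $Z^\circ$. Near its general point, $\mu$ is comparable to $|w_1|^{-2b_\Gamma}dV_w$. By \eqref{eq:poincare} and tameness of $v_0$,
\[
 \int\Bigl(\frac{|a^1|^2}{\log^2|w_1|}+\sum_{j>1}|a^j|^2\Bigr)|w_1|^{-2b_\Gamma}\,dV_w<\infty.
\]
Thus $a^j$ has no pole along $\Gamma$ for $j>1$. The coefficient $a^1$ of $w_1\partial_{w_1}$ has at most a simple pole, and it has none if $b_\Gamma>0$. As a section of the locally free sheaf $T_{\mathcal X}(-\log B)|_Z$, the lift $v$ therefore has no polar divisor in $Z^\circ$. Hence $\rho_y^\circ(\xi)=0$.

Conversely, let $v$ be a regular logarithmic lift of $\xi\neq0$ on $Z^\circ$. Choose a section $\tilde s$ of $E_m|_{\mathbb D}$ with $\tilde s(0)$ general. Then $\gamma=\Lie_v\tilde s$ is a rational section of $m(K_Z+B)$ whose poles lie on $\Sigma$. We show that it has no poles. For a general $\sigma\in R_N$ and $k\gg0$, the product $\gamma^{N/m}\sigma^k$ belongs to $R_{(k+1)N}$, so it vanishes along $(k+1)\Sigma$. On the components of $\Sigma$, the orders of $\sigma^k$ are exactly those of $k\Sigma$. Hence $\gamma\in R_m$.

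Subtracting $t$ times an extension of $\gamma$ from $\tilde s$ gives a section $s$ with $s(0)=\tilde s(0)$ and $\Lie_vs=0$. Since $U\subseteq Z^\circ$, Proposition~\ref{prop:poles} applies. Proposition~\ref{prop:level} at level $m$, applied to a $G$-orthonormal basis, gives a null frame. By Lemma~\ref{lem:criterion}, $\xi\in\ker\tau_y$. The formula for $\ker K_y$ follows from (F2).

Finally let $\Delta=0$. Then $B=0$ and the support of $P$ is the exceptional locus of $\pi$. The stable base locus of $K_Z$ is the union of $P|_Z$ and the inverse image of the stable base locus of $K_{X_y}$. So $\pi$ identifies $Z^\circ$ with the complement of the latter locus in $X_y$, up to a subset of codimension at least two. Sections of $T_X|_{X_y}$ extend across that subset. This proves the last assertions.
\end{proof}

\subsection{The generic rank}
The passage from a Kodaira--Spencer kernel to a field of definition follows the method of \cite{Kawamata,Ambro}.

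\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Put $d=\dim Y$. We may shrink $Y$ and make \'etale base changes, since $\tau$ is compatible with both. As $P$ is effective and exceptional, the geometric generic fiber of $(\widetilde X,B)$ also has a good minimal model, crepant birational to the one in (M) \cite[Lemma~2.10]{HX}. After spreading it out, we have a birational contraction
\[
 (\widetilde X,B)\dashrightarrow(X',B'),\qquad f':X'\to Y,
\]
that restricts to a good minimal model on each fiber. The divisors contracted on a fiber are exactly the divisorial components of its stable base locus. So $Z^\circ$ and $X'_y$ are isomorphic outside subsets of codimension at least two. After shrinking $Y$, this isomorphism is induced by one between open subsets of the total spaces.

Let $\mathcal T$ be the reflexive sheaf of vector fields on $X'$ tangent to $B'$. Shrink $Y$ so that the restrictions $\mathcal T|_{X'_y}$ are reflexive, $f'_*\mathcal T$ is locally free and commutes with base change, and $f'_*\mathcal T\to T_Y$ has constant rank $e$. Its image $\mathcal F$ is an integrable algebraic subbundle. A logarithmic lift on $Z^\circ$ is the same as a lift in $H^0(X'_y,\mathcal T|_{X'_y})$. Theorem~\ref{thm:kernel} therefore gives
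\[
 \ker\tau=\mathcal F,\qquad\rk\tau=d-e.
\]

Local sections of $\mathcal F$ lift to sections of $\mathcal T$. Since $f'$ is proper, their flows identify nearby fiber pairs along each leaf. The scheme of isomorphisms between fiber pairs, over $Y\times Y$, has countably many components, each of finite type. By Baire's theorem, one of them has an image that dominates the first factor with general fiber of dimension at least $e$. A general complete intersection $Y_1\subseteq Y$ of codimension $e$ meets this general fiber. Thus the geometric generic fiber of $(X',B')$ is isomorphic to the fiber over a $\overline{\mathbb C(Y)}$-point of $Y_1$. This gives $\Var(f,\Delta)\leq d-e$.

For the opposite inequality, spread out a pair that realizes $\Var(f,\Delta)$. After a further base change and shrinking, there is a smooth morphism $Y\to Y_2$ with $\dim Y_2=\Var(f,\Delta)$, such that $(X',B')$ is fiberwise crepant birational to the pullback of a family over $Y_2$. The space of rational $m$-canonical forms $\sigma$ with $\operatorname{div}(\sigma)+mB\geq0$ is unchanged by passage to a minimal model and by crepant birational maps. Hence $E_m$ is generically pulled back from $Y_2$. In a pulled-back frame, the operator $T_y$ and its fixed point are constant along the fibers of $Y\to Y_2$. So $\tau$ vanishes on these fibers, and $d-e\leq\Var(f,\Delta)$.

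The rank of $K$ now follows from (F2). The real form associated with $\tau$ is closed and has kernel $\mathcal F$. By Cartan's formula it descends to the local leaf spaces, where it is positive definite.
\end{proof}

\section{Bigness, numerical dimension and vanishing}\label{sec:global}

Here $\Delta=0$. We follow the global arguments of \cite[\S\S5 and 7]{FX}, with Theorem~\ref{thm:rank} as the new input. None of the results quoted below assumes general type or any property of the pluricanonical map.

\begin{proof}[Proof of Theorem~\ref{thm:big}]
Over a dense Zariski-open subset of $Y$ we are in the standard setting. By Theorem~\ref{thm:rank} and (F2), $G$ is strictly Nakano positive on $U_m^\circ$. Choose a smooth projective modification $g:\widetilde Y\to Y$ such that $\mathcal V=g^*E_m/\mathrm{tors}$ is locally free. By \cite[Theorem~5.3]{FX}, the pullback of $G$ extends to a singular Griffiths-semipositive metric on $\mathcal V$.

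The quotient metric on $\mathcal O_{\mathbb P(\mathcal V)}(1)$ thus has a positive curvature current, which is smooth and positive definite on a nonempty open set. This line bundle is big by \cite[Theorem~1.2]{Boucksom}. It is the birational pullback of the tautological bundle on the dominant component of $\mathbb P(E_m)$ \cite[Lemma~5.5]{FX}. So $E_m$ is tautologically big. Tautological bigness passes to all ordinary symmetric powers by \cite[Lemma~5.6]{FX}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
By invariance of plurigenera, the standard setting holds over all of $Y$. The metric $G$ is continuous and positive definite there \cite[Lemma~2.5]{FX}. The induced weights on $\det E$ and $\mathcal O_{\mathbb P(E)}(1)$ are continuous, and plurisubharmonic over $\Ureg$. They are therefore plurisubharmonic everywhere.

Over $U_m^\circ$ the first curvature has rank $\Var(f)$. In a Chern-normal frame, the second is the sum of the vertical Fubini--Study form and a horizontal form lying between $\sigma_*\tau$ and $r\tau$. Its rank is $r-1+\Var(f)$. By \cite[Lemma~7.2]{FX}, a line bundle with such a metric is nef, and its numerical dimension equals the rank of the curvature off a proper analytic set. This proves (1).

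Give $Q$ a flat unitary metric. By (F2), the Nakano curvature of $\Sym^aE\otimes(\det E)^{-b}\otimes Q$ on $\Ureg$ is at least $(a\sigma_*-b)\,\tau\otimes I$. On $U_m^\circ$ exactly $d-\Var(f)$ eigenvalues of $\tau$ vanish. The curvature operator on $(d,q)$-forms is therefore positive definite there when $q>d-\Var(f)$. By \cite[Lemma~7.5]{FX}, adjoint cohomology in degree $q$ vanishes for a bundle with a continuous metric that is smooth and Nakano semipositive off a proper analytic set, provided this operator is positive definite almost everywhere. This proves (2).
\end{proof}

\end{document}
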